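\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\sKU}{{}^{*}KU}
\newcommand{\sZ}{{}^{*}\Z}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Catperf}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Map}{\mathrm{Map}}
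\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\tr}{\mathrm{tr}}
\begin{document}
\title{An Ehresmann theorem for dg categories and twisted K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a version of topological $K$-theory of dg categories which is a local system, torsion included, on every smooth and proper family over a smooth complex variety. The family need not come from geometry. The theory agrees with Blanc's on admissible subcategories of smooth projective varieties, and its Chern character is horizontal for the Gauss--Manin connection. It follows that the periodic cyclic homology of every noncommutative deformation of such a category has the integral structure predicted by Katzarkov, Kontsevich and Pantev. We also deduce that the twisted topological $K$-theory of a variety is invariant under noncommutative deformation.
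\end{abstract}
\maketitle

\section{Introduction}

Among the realizations of the motive of a complex variety, the Betti realization has a special role. It is integral, and by Ehresmann's theorem it does not change when the variety moves in a smooth proper family. De Rham cohomology does change, through its Hodge filtration. The theory of periods and of variations of Hodge structure comes from comparing the two.

In noncommutative algebraic geometry a variety is replaced by a smooth and proper dg category $T$. The de Rham side is then well understood. Periodic cyclic homology $HP(T)$ has a Hodge filtration whose spectral sequence degenerates \cite{kaledin}. In families it has a Gauss--Manin connection \cite{getzler}, with regular singularities and quasi-unipotent local monodromy \cite{pvv}. Katzarkov, Kontsevich and Pantev \cite[\S2.2.6]{kkp} predicted that there is a Betti side as well: a natural lattice in $HP(T)$, horizontal in families. Our subject is the Ehresmann theorem which should underlie it.

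\subsection{Topological $K$-theory of complex dg categories}
Blanc \cite{blanc} constructed a $KU$-module $K^{top}(T)$ and a Chern character $\Ch:K^{top}(T)\to HP(T)$. His lattice conjecture asserts that $\Ch\otimes\C$ is an equivalence for smooth and proper $T$. It is known for varieties \cite{blanc}, for many stacks \cite{hlp,khan}, and for proper connective dg algebras \cite{konovalov}. We call $T$ \emph{geometric} if it is an admissible subcategory of $\Perf(X)$ for a smooth projective variety $X$. This includes the twisted categories $\Perf(X,\alpha)$ \cite{bernardara}, for which Moulinos \cite{moulinos} identified $K^{top}$ with twisted topological $K$-theory.

\subsection{Families}
For a category $T$ linear over a variety $S$, Moulinos defined a sheaf of spectra $K^{top}_S(T)$ on $S(\C)$. He proved it locally constant when $T$ comes from a derived Azumaya algebra. Perry \cite{perry} proved it locally constant when $T$ is an admissible subcategory of a smooth proper family of varieties, by reduction to the classical Ehresmann theorem. This hypothesis of geometric origin persists in recent applications \cite{perry2}.

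A noncommutative deformation of a variety has no evident embedding of this kind, and no underlying topological space. Integral structures are known for particular deformations, such as quantum tori \cite{lp}, and Gauss--Manin transport has been studied for deformations of topological algebras \cite{yashinski}. The basic difficulty in general is that the objects of one fibre need not deform to the nearby fibres. We shall show that they always deform \emph{asymptotically}, and that this suffices to transport $K$-theory.

\subsection{Statement of Results}
Fix a nonprincipal ultrafilter on $\mathbb N$. Let $\sKU$ and $\sZ$ be the corresponding ultrapowers of $KU$ and $\Z$.

\begin{thm}\label{A}
There is a lax symmetric monoidal localizing invariant $K^{as}:\Catperf(\C)\to\mathrm{Mod}_{\sKU}$, receiving a multiplicative map from $K^{top}$, with the following properties.
\begin{enumerate}
\item If $T$ is geometric, then $K^{top}(T)\otimes_{KU}\sKU\simeq K^{as}(T)$.
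\item For every smooth variety $S$ and every smooth and proper $S$-linear category $T$, there is a locally constant sheaf of $\sKU$-modules $K^{as}_S(T)$ on $S(\C)$ with stalks $K^{as}(T_s)$. It is natural in $T$ and $S$ and compatible with external products.
\end{enumerate}
\end{thm}

The ultrapower can be removed on homotopy groups, by means of the Chern character.

\begin{thm}\label{B}
There is a lax symmetric monoidal functor $K^{an}_*$ from smooth and proper dg categories over $\C$ to graded abelian groups, and a natural multiplicative factorization
\[
K^{top}_*(T)\longrightarrow K^{an}_*(T)\xrightarrow{\ \Ch\ }HP_*(T)
\]
of Blanc's Chern character, with the following properties.
\begin{enumerate}
\item If $T$ is geometric, then $K^{top}_*(T)\cong K^{an}_*(T)$.
\item For every smooth and proper family $T$ over a smooth variety $S$, the groups $K^{an}_*(T_s)$ form a local system on $S(\C)$, and $\Ch$ is horizontal for the Gauss--Manin connection.
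\end{enumerate}
\end{thm}

Let \emph{deformation equivalence} be the equivalence relation generated by being two fibres of a smooth and proper family of dg categories over a connected smooth variety.

\begin{cor}\label{C}
Let $T$ be deformation equivalent to a geometric category $T_0$. Then $K^{an}_*(T)\cong K^{top}_*(T_0)$, and
\[
\Ch:K^{an}_*(T)\otimes\C\longrightarrow HP_*(T)
\]
is an isomorphism. The pairing between $K^{an}_*(T)$ and $K^{an}_{-*}(T^{op})$ is perfect modulo torsion, and $K^{as}(T)\otimes_{\sKU}K^{as}(D)\simeq K^{as}(T\otimes D)$ for every $D$.
\end{cor}

Thus the predicted lattice exists on all noncommutative deformations of geometric categories. Theorem \ref{B} also controls torsion, which cyclic homology cannot see.

\begin{cor}\label{D}
Let $X,X'$ be smooth projective varieties with Brauer classes $\alpha,\alpha'$. If $\Perf(X,\alpha)$ and $\Perf(X',\alpha')$ are deformation equivalent, then the twisted $K$-theory spectra $KU^{\widetilde\alpha}(X(\C))$ and $KU^{\widetilde\alpha'}(X'(\C))$ have isomorphic homotopy groups.
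\end{cor}

We do not prove Blanc's conjecture. We do not know whether $K^{top}_*(T)\to K^{an}_*(T)$ is an isomorphism when $T$ is not geometric, nor whether $K^{an}_*(T)$ spans $HP_*(T)$ for every smooth and proper $T$.

The main step is the following. A module over one fibre satisfies the relations of a nearby fibre up to an error $\varepsilon$. We enlarge it by a long telescope of free modules, cancel the error along the telescope, and switch the cancellation off slowly. The error drops to $\varepsilon^{1+\kappa}$ while the operator norms hardly grow, so the step can be repeated indefinitely on a \emph{fixed} neighbourhood.

Several ideas are borrowed. Approximate representations were used to represent $K$-theory in \cite{cgm,ch}. The slow cutoff is in the spirit of Berg's technique \cite{berg}, and the finite presentation comes from Mather's trick \cite{mather}. Enlarging an object to remove an infinitesimal obstruction goes back to \cite{lvdb}.

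Sections \ref{s2} and \ref{s3} collect background. We define $K^{as}$ in Section \ref{s4} and prove the extension result for modules in Section \ref{s5}. Theorem \ref{A} is proved in Section \ref{s6} and Theorem \ref{B} in Section \ref{s7}. The applications are in Section \ref{s8}.

\section{Higher categorical preliminaries}\label{s2}

\subsection{Smooth and proper categories}
For a commutative $\C$-algebra $R$, let $\Catperf(R)$ be the $\infty$-category of small, idempotent complete, $R$-linear stable $\infty$-categories. We regard dg categories as objects of it, and additive categories and algebras too, through their perfect complexes. A smooth and proper $T$ is dualizable with dual $T^{op}$. We write $\mathrm{ev}:T\otimes_RT^{op}\to\Perf(R)$ for the evaluation and $\delta\in T^{op}\otimes_RT$ for the diagonal. Such a $T$ has a compact generator \cite{toenaz}. By \cite[Proposition 2.2, Corollary 2.13]{tv}, it has the form $\Perf(A)$ with $A$ a homotopy retract of a finite cell dg $R$-algebra.

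\subsection{Differential objects}\label{diff}
Let $\A$ be an idempotent complete $R$-linear additive category with an automorphism $[1]$. Let $\cP(\A)$ be the dg category of pairs $(V,\partial)$, where $\partial:V\to V[1]$ has square zero and $\Hom^i(V,W)=\A(V,W[i])$. Such a pair need not be a finite extension of pairs with $\partial=0$, so we need a substitute for the Euler characteristic.

The category $\mathcal E(\A)=Z^0\cP(\A)$, with the sequences that split in $\A$, is a Frobenius exact category with stable category $H^0\cP(\A)$. Its projectives are the summands of the contractible objects $I(V)=V\oplus V[-1]$. Let $\mathcal I(\A)$ be the full subcategory on the $I(V)$. By \cite{kv,rickard} there is an exact sequence
\begin{equation}\label{frob}
\Perf(\mathcal I(\A))\longrightarrow D^b(\mathcal E(\A))\longrightarrow\cP(\A).
\end{equation}
We have $\Hom(I(V),I(W))=\A(V,W)\oplus\A(V,W[-1])$, and the second summand is a square-zero ideal. Multiplying it by a variable is an $\mathbb A^1$-homotopy. Hence $I:\A\to\mathcal I(\A)$ induces an equivalence on every $\mathbb A^1$-invariant localizing invariant $H$.

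In our examples the objects of $\A$ are $\Z$-graded, and there is a category $\A^\circ$ of ungraded objects. The even and odd parts are exact functors $\mathcal E(\A)\to\A^\circ$ whose composites with $I$ are canonically isomorphic. By \eqref{frob}, their difference defines a map
\[
\eu:H(\cP(\A))\longrightarrow H(\A^\circ),
\]
natural in $\A$ and in $H$. If $\A$ consists of the finitely generated graded projective modules over a ring, then $\cP(\A)$ is its category of perfect complexes and $\eu$ is the identity.

\section{Topological $K$-theory and the Gauss--Manin connection}\label{s3}

\subsection{Topological $K$-theory}
Topological realization of presheaves of spectra on smooth affine varieties is left adjoint to $W\mapsto\Map((-)(\C),W)$. The spectrum $K^{st}(T)$ is the realization of $Y\mapsto K(T\otimes\cO(Y))$. One has $K^{st}(\C)=ku$ and $K^{top}(T)=K^{st}(T)[\beta^{-1}]$. The Chern character is obtained by adjunction from
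\begin{equation}\label{ch}
K(T\otimes\cO(Y))\to HP(T\otimes \cO(Y))\simeq HP(T)\otimes_{\C[u^{\pm1}]}HP(Y)\to\Map(Y(\C),HP(T)),
\end{equation}
where the last map comes from the Hochschild--Kostant--Rosenberg and de Rham maps \cite{blanc}. All these maps are multiplicative; for the first, see \cite{bgt}.

Both $K^{top}$ and $HP(-/R)$ are $\mathbb A^1$-invariant localizing invariants. Both send nilpotent extensions of ordinary algebras to equivalences, by \cite[Theorem 1.2]{konovalov} and \cite{goodwillie,lt} respectively.

\begin{lem}\label{kunneth}
Let $T$ be geometric. Then $K^{top}(T)$ is a dualizable $KU$-module with dual $K^{top}(T^{op})$. If $H$ is a lax symmetric monoidal functor from $\Catperf(\C)$ to spectra with a multiplicative map from $K^{top}$, then $K^{top}(T)\otimes_{KU}H(D)\simeq H(T\otimes D)$ for all $D$.
\end{lem}
\begin{proof}
The class of $\delta$ lifts to an element $\widetilde\delta\in\pi_0(K^{top}(T^{op})\otimes_{KU}K^{top}(T))$. For $T=\Perf(X)$ this follows from \cite[Theorem 1.1]{blanc} and the K\"unneth theorem in topology, and the property passes to retracts. The triangle identities for $(\mathrm{ev},\delta)$ show that $\mathrm{ev}$ and $\widetilde\delta$ form a duality. They also show that multiplying by $\widetilde\delta$ and applying $\mathrm{ev}$ is inverse to the product map.
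\end{proof}

In particular, for geometric $T$ the groups $K^{top}_i(T)$ are finitely generated, their pairing with $K_{-i}^{top}(T^{op})$ is perfect modulo torsion, and $\Ch\otimes\C$ is an isomorphism.

\subsection{The Gauss--Manin connection}
Let $R$ be smooth over $\C$, and let $T$ be any $R$-linear category. Tensoring $HH(T/\C)$ over $HH(R/\C)$ with the truncation $R\oplus\Omega^1_R[1]$ gives a circle-equivariant cofibre sequence
\begin{equation}\label{gm}
HH(T/R)\otimes_R\Omega^1_R[1]\longrightarrow HH^{(1)}(T)\longrightarrow HH(T/R).
\end{equation}
Up to a factor of $u$, its boundary map on Tate constructions is the Gauss--Manin connection $\nabla$; see \cite{getzler} and \cite[\S3]{pvv}. In particular $\nabla$ is a natural transformation of localizing invariants.

If $T$ is smooth and proper, then $HP_i(T/R)$ is a flat vector bundle with fibres $HP_i(T_s)$ \cite{kaledin,mathew}. The K\"unneth isomorphisms and the perfect pairing induced by $\mathrm{ev}$ are horizontal. We write $P^\nabla_\gamma$ for parallel transport along a path $\gamma$.

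\section{Asymptotic $K$-theory}\label{s4}

Let $M$ be a smooth manifold with corners. We consider sequences $V=(V_n)$ of finite-dimensional $\Z$-graded Hilbert spaces with $\dim V_n=O(n^d)$ for some $d$. No bound is imposed on the degrees.

\begin{defn}
A sequence of smooth maps $a_n:M\to\Hom(V_n,W_n)$ has \emph{order $p$} if each of its derivatives is $O(n^{-p+\sigma})$ in operator norm, on each compact set and for each $\sigma>0$. We identify sequences which agree for large $n$.

Let $\A(M)$ be the category whose morphisms are the degree-preserving sequences of order $0$. For $p\geq1$, let $\A_p(M)$ be its quotient by the sequences of order $p$. Both are understood to be idempotent completed. We put
\[
\N(M)=\cP(\A_1(M)),\qquad \N^{ex}(M)=\cP(\A(M)).
\]
\end{defn}

These are symmetric monoidal $C^\infty(M)$-linear dg categories, contravariant in $M$. For a complex manifold $U$, holomorphic sequences give a variant $\N^{hol}(U)\to\N(U)$. By the Cauchy estimates, the order of a holomorphic sequence can be tested without derivatives.

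For a presheaf $\mathcal C$ of $C^\infty$-linear categories or algebras, put
\[
\kk(\mathcal C)=|K(\mathcal C(\Delta^\bullet))|[\beta^{-1}].
\]
Here $\beta$ comes from the realization of the connective $K$-theory of $C^\infty(\Delta^\bullet)$. This realization is the group completion of $\coprod_r BGL_r(\C)$, namely $ku$. The functor $M\mapsto\kk(\mathcal C(M\times-))$ is invariant under smooth homotopy. For both facts, see \cite{bnv}.

\begin{lem}\label{hensel}
\begin{enumerate}
\item For a presheaf of ordinary algebras, $\kk$ may be computed with connective $K$-theory. In particular $\kk(C^\infty)=KU$.
\item For every $V$ and $p\geq 1$, the map $\End_{\A}(V)\to\End_{\A_p}(V)$ induces an equivalence on $\kk$.
\item $\kk(\N^{ex})\simeq\kk(\N)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The spectrum $\tau_{<0}K$ is a filtered colimit of finite extensions of the layers $K_{-i}$. The realization of each layer is a module over $|K_0(C^\infty(\Delta^\bullet))|=H\Z$, so $\beta$ acts on it by zero.

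(2) Evaluating on $\Delta^\bullet$ gives a surjection of simplicial rings $B\to B/J$. Matrices in $1+M_r(J)$ are invertible. If $a^2-a\in M_r(J)$, then
\[
\tfrac12+(a-\tfrac12)(1+4(a^2-a))^{-1/2}
\]
is an idempotent congruent to $a$. So $K_0(B)=K_0(B/J)$ in each simplicial degree, and $GL_r(B)\to GL_r(B/J)$ is onto with kernel $1+M_r(J)$.

This kernel is a contractible simplicial set, since $M_r(J)$ is a module over the contractible simplicial ring $C^\infty(\Delta^\bullet)$. Thus $|BGL(B)|\simeq|BGL(B/J)|$. The realizations of the plus constructions are then homology equivalent connected infinite loop spaces, hence equivalent. Now apply (1).

(3) A map $[m]\to[1]$ gives a function $\lambda:\Delta^m\to[0,1]$. The exact functors $(V,\partial)\mapsto(V,\lambda\partial)$ form a simplicial homotopy, so $\kk(\mathcal E(\A))\simeq\kk(\A)$. Likewise $\kk(\mathcal I(\A))\simeq\kk(\A)$. By \eqref{frob}, $\kk(\N^{ex})$ is the cofibre of an endomorphism of $\kk(\A)$. The same holds compatibly for $\N$ and $\A_1$. Finally $\kk(\A)\simeq\kk(\A_1)$, by (2) and passage to a filtered colimit over $V$.
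\end{proof}

The lemma and its proof also apply when the exponent $d$ is fixed.

An object of $\N^{ex}(M)$ is an honest complex for all large $n$. More precisely, $\N^{ex}$ is the filtered colimit over $n_0$ of the analogous categories of sequences indexed by $n\geq n_0$, and these have symmetric monoidal functors to $\Perf(C^\infty(M))$, one for each $n$. We obtain a map of $\mathbb E_\infty$-rings
\[
\ind:\kk(\N)\simeq\kk(\N^{ex})\longrightarrow\mathop{\mathrm{colim}}_{n_0}\prod_{n\geq n_0}KU\longrightarrow\sKU .
\]

\begin{defn}
The \emph{asymptotic $K$-theory} of $T\in\Catperf(\C)$ is
\[
K^{as}(T)=\kk(T\otimes\N)\otimes_{\kk(\N)}\sKU .
\]
\end{defn}

This is a lax symmetric monoidal localizing invariant with $K^{as}(\C)=\sKU$. Restricting functions on $Y$ to smooth simplices in $Y(\C)$ gives a map
\[
K(T\otimes\cO(Y))\to\Map(Y(\C),\kk(T\otimes C^\infty)).
\]
By adjunction, and using constant sequences, we get a multiplicative map $K^{top}\to K^{as}$. Theorem \ref{A}(1) now follows from Lemma \ref{kunneth}.

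\section{Almost modules}\label{s5}

In this section $S=\mathrm{Spec}\,R$ is smooth and $T$ is smooth and proper over $R$. We fix a smooth closed subvariety $Z\subset S$, a point $s_0\in Z(\C)$, and an $R$-linear exact functor $E:T\to\Perf(Z)$.

\begin{prop}\label{extend}
There are a neighbourhood $U$ of $s_0$ in $S(\C)$ and an $R$-linear functor $\Phi:T\to\N^{hol}(U)$ with the following properties. Put $U_Z=U\cap Z(\C)$.
\begin{enumerate}
\item The restriction of $\Phi$ to $U_Z$ is the value at $1$ of a functor $T\to\N^{ex}(U_Z\times[0,1])$ whose value at $0$ has the form $E\oplus\Phi'\oplus\Phi'[-1]$.
\item For $s\in U_Z$ and large $n$, the $n$-th component of $\Phi_s$ has the same class as $E_s$ in $K_0\mathrm{Fun}(T_s,\Perf(\C))$.
\end{enumerate}
\end{prop}

We may replace $S$ by an affine neighbourhood of $s_0$. Write $T=\Perf(A)$ with $A$ cofibrant. After shrinking $S$, the left module $A$ is quasi-isomorphic to a dg $A$-module $G$ which is finite free as a graded $R$-module. Similarly, $E$ is given by a dg $A$-module which is finite free over $\cO(Z)$.

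\subsection{A finite presentation}
The algebra $A$ need not have a finite cell structure, but $A[z^{\pm1}]$ does.

\begin{lem}\label{cells}
There is a dg algebra $C=R\langle z^{\pm1},x_2,\dots,x_q\rangle$, with $z$ a cycle of degree $0$ and $dx_i\in R\langle z^{\pm1},x_2,\dots,x_{i-1}\rangle$, and there is a quasi-isomorphism $\varphi:C\to A[z^{\pm1}]$ with $\varphi(z)=z$ and $\varphi(x_i)\in A$. The inclusion of $A$ lifts along $\varphi$, up to homotopy, to a map $A\to C$.
\end{lem}
\begin{proof}
Choose a finite cell algebra $C_0$, maps $i:A\to C_0$ and $r:C_0\to A$, and a homotopy $ri\simeq\mathrm{id}$. Let $\mathrm{Cyl}(C_0)$ be the standard cylinder, obtained from $C_0*C_0$ by attaching one cell for each cell of $C_0$. Let $C$ be the pushout of
\[
C_0*R[z^{\pm1}]\longleftarrow C_0*C_0\longrightarrow\mathrm{Cyl}(C_0),
\]
where the left map is $y\mapsto zyz^{-1}$ on the first factor and $ir$ on the second. The map $r$ and the induced homotopy $r\simeq rir$ define $\varphi$, and $i$ gives the lift.

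A functor out of $\Perf(C)$ consists of an object with an action of $C_0$, an automorphism $z$, and a homotopy between the two resulting actions of $C_0$. Thus $\Perf(C)$ is the coequalizer of $\mathrm{id}$ and $ir$ on $\Perf(C_0)$. The map $r$ identifies it with the coequalizer of $\mathrm{id}$ and $ri$ on $\Perf(A)$, because both compute the colimit of the diagram $\Perf(A)\rightleftarrows\Perf(C_0)$. As $ri\simeq\mathrm{id}$, this is $\Perf(A[z^{\pm1}])$. The resulting equivalence is extension of scalars along $\varphi$, so $\varphi$ is a quasi-isomorphism.
\end{proof}

\subsection{The telescope}
We use dg $C$-bimodules which are finite semi-free as right modules. For two such, $M$ and $M'$, the derived Hom is computed by
\[
\Hom_C(M,M')\oplus\mathrm{Der}_R(C,\Hom_C(M,M'))[-1],
\]
since $\ker(C\otimes_R C\to C)$ is semi-free on the generators of $C$. So every morphism in the derived category is represented by a cocycle. Its cone is $M'\oplus M[1]$, with triangular differential and triangular left action whose off-diagonal entries are the components of the cocycle.

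Let $\mathbf G=G\otimes_RC$, with $x_i$ acting on the left by $\varphi(x_i)\otimes1$ and $z$ by $1\otimes z$. Under $\varphi$ it corresponds to the bimodule $(A\otimes_RA)[z^{\pm1}]$. Since $A$ is smooth, the diagonal bimodule $C$ is a retract of a bimodule $Y$ built by cones from $m$ shifts of $\mathbf G$, for some $m$. Write $j:C\to Y$ and $r:Y\to C$, with $rj\simeq1$, and choose cocycles representing $j$ and $e=jr$.

Take copies $Y_\nu,Y'_\nu$ of $Y$ for $\nu\geq0$. Let $Q_\infty$ be the fibre of the map
\[
\Psi:C\oplus\bigoplus_\nu Y'_\nu\longrightarrow\bigoplus_\nu Y_\nu
\]
with components $j:C\to Y_0$, $1-e:Y'_\nu\to Y_\nu$ and $e:Y'_\nu\to Y_{\nu+1}$.

As a map of right modules, $\Psi$ has a homotopy inverse, with components $r:Y_0\to C$, $1-e:Y_\nu\to Y'_\nu$ and $e:Y_{\nu+1}\to Y'_\nu$. The required homotopies are taken from a finite list. So $\Psi$ is invertible up to homotopy in the dg category of matrices which are banded in $\nu$ and have finitely many distinct entries. Consequently the right module $Q_\infty$ has a contracting homotopy $h$ which is such a matrix.

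Let $Q_N$ be the quotient of $Q_\infty$ obtained by discarding the indices $\nu>N$, and truncate $h$ accordingly. The blocks of $Q_N$ are a copy of $C$, which we give the label $(\nu,a)=(0,0)$, and shifts of $\mathbf G$ with labels $(\nu,a)$. Here $1\leq a\leq m$ for the layers of $Y'_\nu$, and $m<a\leq2m$ for those of $Y_\nu[-1]$. We order the layers so that every off-diagonal entry of the differential and of the left action strictly increases $a$.

\subsection{Reducing the curvature}
Fix a compact neighbourhood $\Sigma$ of $s_0$. All constants below depend only on $\Sigma$ and on the data already chosen. Put $x_1=z$.

An \emph{almost module} at $s\in\Sigma$ is a finite-dimensional graded Hilbert space $V$ with an operator $\partial$ of degree one and an action of the underlying graded algebra of $C_s$. Its \emph{curvature} $F$ has the components
\[
F_0=\partial^2,\qquad F_i=[\partial,x_i]-dx_i\quad(1\leq i\leq q).
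\]
We call $V$ \emph{exact} if $F=0$, that is, if it is a dg module. We put $\|V\|=\max(2,\|\partial\|,\|x_i\|)$. For each $y\in C$, the Leibniz rule expresses
\begin{equation}\label{leibniz}
[\partial,y]-dy\ \text{ as a sum of terms }\ y'F_iy'',\qquad y',y''\in C .
\end{equation}

The first lemma removes curvature where the underlying complex is contractible.

\begin{lem}\label{correct}
There is a constant $c$ with the following property. Let $W$ be an almost module, let $h,\chi$ be operators on $W$ of degrees $-1,0$, and let $0<\varepsilon\leq B^{-c}$. Suppose that $\|W\|,\|z^{-1}\|,\|h\|,\|\chi\|\leq B$. Suppose also that $F$, $\chi([\partial,h]-1)$, and the commutators of $\chi$ with $\partial,x_i,h$ all have norm at most $B\varepsilon$. Then the operators of $W$ can be changed by at most $B^c\varepsilon$ so that the new curvature $F'$ satisfies
\[
\|F'-(1-\chi)F\|\leq B^c\varepsilon^2 .
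\]
The change is a fixed polynomial in the given operators and $z^{-1}$, with coefficients in $R$. It vanishes when $F=0$.
\end{lem}
\begin{proof}
In this proof $O(\cdot)$ allows a factor of a fixed power of $B$. Put $x_0=\partial$, and let $DF_i(\xi)$ be the derivative of $F_i$ in a direction $\xi=(\xi_0,\dots,\xi_q)$. Then $DF_i(\xi)=[\partial,\xi_i]+DF_i(\xi_{<i})$, where $\xi_{<i}$ is $\xi$ with its entries from the $i$-th onwards set to zero. Define recursively
\[
G_i=F_i+DF_i(\xi_{<i}),\qquad \xi_i=-hG_i,\qquad R_i=F_i+DF_i(\xi).
\]
All of these are $O(\varepsilon)$, and
\[
R_i=(1-[\partial,h])G_i+h[\partial,G_i].
\]

We have $[\partial,F_0]=0$. For $i\geq1$, the identity $[\partial,F_i]=[F_0,x_i]-[\partial,dx_i]$ and \eqref{leibniz} give a Bianchi identity
\[
[\partial,F_i]=\sum y'F_ly'',\qquad l<i,
\]
valid for arbitrary operators. Differentiate it in the direction $\xi_{<i}$ and add the result to it. This gives $[\partial,G_i]=\sum y'R_ly''+O(\varepsilon^2)$.

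By induction on $i$, modulo $O(\varepsilon^2)$ the operator $R_i$ is a sum of terms $y'(1-[\partial,h])G_ly''$, where now $y'$ may involve $h$. Commuting $\chi$ past $y'$ shows that $\chi R_i=O(\varepsilon^2)$.

Replace $x_i$ by $x_i+\chi\xi_i$ for $0\leq i\leq q$. The operator $z$ stays invertible. Since $DF_i(\chi\xi)=\chi DF_i(\xi)+O(\varepsilon^2)$, Taylor's formula gives
\[
F'_i=F_i+DF_i(\chi\xi)+O(\varepsilon^2)=(1-\chi)F_i+\chi R_i+O(\varepsilon^2).\qedhere
\]
\end{proof}

\begin{lem}\label{improve}
There are $\kappa,c>0$ such that the following holds for all small $\varepsilon>0$. Let $V$ be an almost module with
\[
\|F\|\leq\varepsilon,\qquad\|V\|\leq\varepsilon^{-\kappa},\qquad\|z-1\|\leq\tfrac12,\qquad V^l=0\ \text{ for }|l|>\varepsilon^{-1}.
\]
Then there is an almost module $V^+$, whose degrees lie within $c$ of those of $V$, with
\begin{gather*}
\|F^+\|\leq\varepsilon^{1+\kappa},\qquad\|V^+\|\leq\|V\|+c,\\
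\|z^+-1\|\leq\|z-1\|+\varepsilon^\kappa,\qquad\dim V^+\leq\varepsilon^{-2}\dim V.
\end{gather*}
The graded space $V^+$ depends only on $\varepsilon$ and the graded space $V$. Its operators depend holomorphically on $s$ and on the operators of $V$.

If $V$ is exact, then $V^+=V^+(1)$ for a holomorphic family of exact modules $V^+(\lambda)$, $|\lambda|\leq2$, satisfying the same estimates. Each $V^+(\lambda)$ is an iterated extension of $V$ and of modules occurring in pairs $M,M[-1]$, and $V^+(0)$ is the direct sum of these.
\end{lem}
\begin{proof}
Put $B=\|V\|$, $L=\lceil1/\varepsilon\rceil$ and $N=3L$. We enlarge the constant $c$ finitely many times during the proof.

\emph{Step 1: the telescope on $V$.} Write $Q_N=P\otimes_RC$ with $P$ a finite free graded $R$-module. Its left action, its differential and $h$ are given by matrices over $C$. Evaluate these matrices on $V$, and add $1\otimes\partial$ to the matrix of the differential. This makes $W=P_s\otimes V$ an almost module with an operator $h$. Its block $(0,0)$ is $V$, and its other blocks are shifts of $G_s\otimes V$.

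By \eqref{leibniz}, the curvature of $W$ has norm at most $B^c\varepsilon$. So do the rows of $[\partial,h]-1$ with $\nu\leq2L$, which are unaffected by the truncation. There is a constant $b$ such that the entries of $\partial,x_i,z^{-1},h,F$ and $[\partial,h]$ change $\nu$ by at most $b$ and change the degree $l$ in the factor $V$ by at most $b$. All these bounds are independent of $N$.

On a diagonal block $G_s\otimes V$ the operators are, up to sign,
\[
\partial_G\otimes1+1\otimes\partial,\qquad1\otimes z,\qquad\varphi(x_i)\otimes1\quad(i\geq2).
\]
Since $\varphi$ is a dg map and $z$ is central in its target, the curvature of this block is
\begin{equation}\label{diag}
F_0=1\otimes\partial^2,\qquad F_1=\pm1\otimes[\partial,z],\qquad F_i=0\quad(i\geq2).
\end{equation}
In particular it strictly increases $l$.

\emph{Step 2: rescaling.} Give the part of $W$ with labels $(\nu,a)$ and $V$-degree $l$ the weight
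\[
w=(2b+1)a+\alpha(\nu)\,l,\qquad\alpha(\nu)=\min(\nu/L,1).
\]
For $0<\eta<1$, to be chosen later, conjugate all operators by $\eta^w$. An entry from weight $w$ to weight $w'$ is thereby multiplied by $\eta^{w'-w}$.

Since $|l|\leq L$, each entry listed above changes $\alpha(\nu)l$ by at most $2b$. So its norm is multiplied by at most $\eta^{-c}$, and by at most $\eta$ if it increases $a$. On the diagonal blocks the only change is that $1\otimes\partial$ is multiplied by $\eta^{\alpha(\nu)}\leq1$. Therefore
\begin{equation}\label{norms}
\|W\|\leq B+c+B^c\eta,\qquad\|z_W-1\|\leq\|z-1\|+B^c\eta .
\end{equation}

Let $\chi$ be multiplication by the function of $\nu$ which is $1$ for $\nu\leq L$, is $0$ for $\nu\geq2L$, and is linear in between. The off-diagonal entries of $F$ increase $a$. Where $\chi\neq1$ we have $\alpha=1$, so by \eqref{diag} the diagonal entries there have also gained a factor of $\eta$. Hence
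\begin{equation}\label{tail}
\|(1-\chi)F\|\leq B^c\eta\,\varepsilon .
\end{equation}

\emph{Step 3: correction.} The operators are banded and $\chi$ has slope at most $1/L\leq\varepsilon$. So the norm hypotheses of Lemma \ref{correct} hold with a fixed power of $B/\eta$ in place of $B$, provided $B^c\eta$ is small. If also $(B/\eta)^c\varepsilon\leq1$, that lemma produces $V^+$. It differs from $W$ by at most $(B/\eta)^c\varepsilon$, and by \eqref{tail}
\[
\|F^+\|\leq\varepsilon\bigl(B^c\eta+(B/\eta)^c\varepsilon\bigr).
\]
Now fix $c\geq1$, and put $\theta=1/(4c)$, $\eta=\varepsilon^\theta$ and $\kappa=\theta/(4c)$. Then $B^c\eta\leq\varepsilon^{3\theta/4}$ and $(B/\eta)^c\varepsilon\leq\varepsilon^{1/2}$, and the sum of these is at most $\varepsilon^\kappa$ for small $\varepsilon$. Together with \eqref{norms}, this gives the norm estimates, with $c+1$ as the constant in the statement. The bounds on dimension and degrees, and the holomorphic dependence, are clear from the construction.

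If $V$ is exact, then $W$ is exact and $V^+=W$. Define $V^+(\lambda)$ by multiplying the entries from layer $a$ to layer $a'$ by $\lambda^{a'-a}$. This is a conjugation for $\lambda\neq0$, so $V^+(\lambda)$ is exact for all $\lambda$. It changes the off-diagonal norms by at most $2^{2m}$, which we absorb into $B^c$. Finally, for $1\leq a\leq m$ the diagonal block $(\nu,a+m)$ is the shift by $[-1]$ of the block $(\nu,a)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extend}]
Make $E$ a $C$-module through $\varphi$, with $z=1$. Lift the entries of the matrices of $\partial$ and $x_i$, $i\geq2$, from $\cO(Z)$ to $R$. This gives a holomorphic family $V^{(0)}$ of almost modules on $\Sigma$ which is exact along $Z$.

Put $\varepsilon_k=\varepsilon^{(1+\kappa)^k}$. Choose $\varepsilon$ so small that $\sum_k\varepsilon_k^\kappa\leq1/2$ and that, for all $k$,
\[
\|V^{(0)}\|+ck\leq\varepsilon_k^{-\kappa},\qquad l_0+ck\leq\varepsilon_k^{-1},
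\]
where $l_0$ bounds the degrees of $V^{(0)}$. Then choose a neighbourhood $U\subset\Sigma$ of $s_0$ on which the curvature of $V^{(0)}$ is at most $\varepsilon$.

Lemma \ref{improve} now applies repeatedly. It gives holomorphic families $V^{(k)}$, all on the same $U$, with curvature at most $\varepsilon_k$, norm $O(k+1)$ and $\|z^{-1}\|\leq2$. Their dimension is at most
\[
\dim V^{(0)}\prod_{i<k}\varepsilon_i^{-2}\leq\dim V^{(0)}\cdot\varepsilon_k^{-2/\kappa}.
\]
Let $V_n=V^{(k)}$ for the least $k$ with $\varepsilon_k\leq1/n$. For large $n$ we have $\varepsilon_k>n^{-1-\kappa}$ and $k=O(\log\log n)$. So $\dim V_n$ grows polynomially, the operators have order $0$, and the curvature has order $1$. Thus $(V_n)$ is an object of $\N^{hol}(U)$ with a strict action of $C$. Restriction along $A\to C$ defines $\Phi$.

Over $U_Z$, run the iteration with $V^+(\lambda)$ in place of $V^+$ at every step. The resulting exact modules are holomorphic in $(s,\lambda)$ and satisfy the same bounds, so they have order $0$ on $U_Z\times[0,1]$. The last sentence of Lemma \ref{improve} gives (1) and (2).
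\end{proof}

\section{Relative asymptotic $K$-theory}\label{s6}

Let $S=\mathrm{Spec}\,R$ be smooth and let $T$ be $R$-linear. A smooth map $f:M\to S(\C)$ makes $\N(M)$ linear over $R$. Put $T_f=T\otimes_R\N(M)$ and
\[
K^{as}(T;f)=|K(T\otimes_R\N(M\times\Delta^\bullet))|[\beta^{-1}]\otimes_{\kk(\N)}\sKU .
\]
When $f$ is the inclusion of a point $s$, this is $K^{as}(T_s)$.

\begin{defn}
The \emph{relative asymptotic $K$-theory} $K^{as}_S(T)$ is the sheaf on $S(\C)$ associated with the presheaf $U\mapsto K^{as}(T;U\subset S(\C))$.
\end{defn}

This is compatible with restriction to affine open subsets, so the definition extends to any smooth $S$.

\begin{proof}[Proof of Theorem \ref{A}(2)]
We may take $S$ affine. Let $s_0\in S(\C)$. Apply Proposition \ref{extend} to the family $T\boxtimes T^{op}$ over $S\times S$, with $Z$ the diagonal and $E=\mathrm{ev}$. We get a functor
\[
\Phi:T\boxtimes T^{op}\longrightarrow\N^{hol}(U\times U),
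\]
where we may take $U$ to be a polydisc around $s_0$. By duality, for any smooth maps $f,g:M\to U$ it gives an $\N(M)$-linear functor
\[
\Delta(f,g):T_f\longrightarrow T_g,
\]
compatible with pullback in $M$. These functors induce maps $K^{as}(T;f)\to K^{as}(T;g)$.

By Proposition \ref{extend}(1), $\Delta(f,f)$ is joined by a functor over $M\times[0,1]$ to one of the form $\mathrm{id}\oplus\Gamma\oplus\Gamma[-1]$. By homotopy invariance and additivity, it induces the identity.

Next put $g_t=(1-t)f+tg$, using the convexity of $U$. The composites $\Delta(g_t,f)\Delta(f,g_t)$ form an endofunctor over $M\times[0,1]$ of the pullback of $T_f$. It joins $\Delta(f,f)^2$ to $\Delta(g,f)\Delta(f,g)$, so the latter also induces the identity. By symmetry, every $\Delta(f,g)$ induces an equivalence.

Let $U'\subset U$ be convex and open, and let $s\in U'$. Take for $f$ the inclusion of $U'$, and for $g:U'\to U$ the constant map at $s$. Since $U'$ is contractible, we get equivalences
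\[
K^{as}(T;U')\xrightarrow{\ \Delta(f,g)\ }K^{as}(T;g)\longrightarrow K^{as}(T_s).
\]
Their composite is restriction to $s$ followed by $\Delta(s,s)$. So restriction to $s$ is an equivalence. It follows that all restriction maps between nonempty convex open subsets of $U$ are equivalences. Hence the sheaf is constant on $U$, with the asserted stalks. Naturality and compatibility with products already hold for the presheaves.
\end{proof}

We write $P_\gamma$ for transport in $K^{as}_S(T)$ along a path $\gamma$. The proof shows that transport from $s$ to $s'$ within $U$ is induced by $\Delta(s,s')$. Indeed, take $U'=U$ and restrict $\Delta(f,g)$ to $s$, with $g$ constant at $s'$.

\section{The Chern character}\label{s7}

Our next aim is to compare $P_\gamma$ with $P_\gamma^\nabla$.

\begin{prop}\label{index}
Let $T$ be smooth and proper over a smooth variety $S$, and let $\gamma$ be a path from $s$ to $s'$. Let $x\in K^{top}_0(T_s)$, and let $\Gamma:T_{s'}\to\Perf(\C)$ be an exact $\C$-linear functor. Then $\Gamma_*P_\gamma x\in\sZ$ and $\Gamma_*P^\nabla_\gamma\Ch(x)\in\C$ are the same ordinary integer.
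\end{prop}

We prove this by taking traces. Fix an integer $d$, restrict from now on to sequences of dimension $O(n^d)$, and fix $p>d$. Let $\bb(M)$ be the ring of order $0$ sequences of $n^d\times n^d$ matrix functions. Let $\bb_p(M)$ be its quotient by the sequences of order $p$. The ungraded categories $\A^\circ$ and $\A_p^\circ$ are Morita equivalent to $\bb$ and $\bb_p$, and $\bb_p\to\bb_1$ is a nilpotent extension.

Since $p>d$, the trace of a sequence of order $p$ tends to zero. So the trace is defined on $\bb_p(\mathrm{pt})$, with values in the space $\mathbb S$ of complex sequences modulo null sequences. We obtain
\begin{equation}\label{tau}
\tau:HP_0(\N(\mathrm{pt}))\xrightarrow{\ \eu\ }HP_0(\bb_1(\mathrm{pt}))\cong HP_0(\bb_p(\mathrm{pt}))\xrightarrow{\ \tr\ }\mathbb S .
\end{equation}

\begin{lem}\label{cw}
Let $y\in K^{top}_0(\N(\mathrm{pt}))$. There is a sequence of integers which represents both the image of $y$ under $\ind$ in $\sZ$ and the element $\tau\Ch(y)\in\mathbb S$.
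\end{lem}
\begin{proof}
By nilpotent invariance, $\eu(y)$ lifts uniquely to $y'\in K^{top}_0(\bb_p(\mathrm{pt}))$. Naturality of $\eu$ gives $\tau\Ch(y)=\tr\,\Ch(y')$.

By Lemma \ref{hensel}, the image of $y'$ in $\pi_0\kk(\bb_p)$ lifts uniquely to $\pi_0\kk(\bb)$. Evaluating the lift at each large $n$ gives integers $m_n\in\pi_0KU$. The map $\eu$ commutes with reduction modulo order $1$ and with evaluation at $n$, and it is the identity on perfect complexes. Hence $(m_n)$ represents $\ind(y)$.

After multiplying by a power of $\beta$, we may assume that $y'$ comes from $K^{st}$, and that its lift comes from the realization of the connective $K$-theory of $\bb(\Delta^\bullet)$. Consider the Chern--Weil map
\[
a_0\otimes\dots\otimes a_k\longmapsto\tfrac1{k!}\tr(a_0\,da_1\cdots da_k).
\]
It is a map of mixed complexes, natural in the simplex, from the Hochschild complex of $\bb_p(\Delta^r)$ to the complex of sequences of forms on $\Delta^r$ modulo those tending to zero with all derivatives. The homotopy operator of the Poincar\'e lemma is continuous, so the periodic complex of the target is $\mathbb S[u^{\pm1}]$.

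On $\bb_p(\mathrm{pt})\otimes\cO(Y)$, restricted to a simplex in $Y(\C)$, this map is the trace tensored with the Hochschild--Kostant--Rosenberg map. By \eqref{ch}, it therefore computes $\tr\,\Ch(y')$. On $\bb(\Delta^\bullet)$ it is, for each $n$, the usual Chern character of $ku$. Dividing by the Chern character of the power of $\beta$ gives $\tr\,\Ch(y')=(m_n)$.
\end{proof}

\begin{lem}\label{flat}
Let $T$ be smooth and proper over a smooth algebra $R$, and let $U\subset(\mathrm{Spec}\,R)(\C)$ be connected and open. Let $\Phi:T\to\N^{hol}(U)$ be $R$-linear. If $\xi$ is a horizontal section of $HP_0(T/R)$ on $U$, then $\tau\Phi_{s*}\xi(s)\in\mathbb S$ is independent of $s\in U$.
\end{lem}
\begin{proof}
Let $B$ be the holomorphic version of $\bb_p(U)$. Let $\mathcal M$ be the module of sequences of holomorphic functions on $U$, modulo those tending to zero locally uniformly. It has a connection $d$. The construction \eqref{tau}, carried out over $R$, gives an $R$-linear map
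\[
HP_0(T/R)\longrightarrow HP_0(B/R)\xrightarrow{\ \tr\ }\mathcal M,
\]
whose value at $s$ is $\tau\Phi_{s*}$. The first arrow is horizontal, because $\nabla$ is a natural transformation and $\eu$ is natural in the invariant.

For the second arrow, consider the mixed complex $\mathcal M\oplus(\mathcal M\otimes\Omega^1_R)[1]$ with Connes operator $d$. The formulas $a_0\mapsto\tr\,a_0$ and $a_0\otimes a_1\mapsto\tr(a_0\,da_1)$ define a map to it from $HH(B/\C)$. The target is $1$-truncated and $HH(B/\C)\to HH^{(1)}(B)$ has $2$-connective fibre, so this map factors through $HH^{(1)}(B)$. For connectivity reasons it extends to a map from \eqref{gm} to the sequence
\[
(\mathcal M\otimes\Omega^1_R)[1]\to\mathcal M\oplus(\mathcal M\otimes\Omega^1_R)[1]\to\mathcal M .
\]
The outer maps are determined on the lowest homotopy groups, where they are $\tr\otimes1$ and $\tr$. Comparing boundary maps shows that $\tr$ is horizontal.

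The image of $\xi$ is therefore a sequence of functions whose differentials tend to zero locally uniformly. Its values at any two points differ by a null sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{index}]
Subdivide $\gamma$ at points $s=s_0,s_1,\dots,s_k=s'$ so that the $i$-th piece lies in a polydisc $U_i$ with a functor $\Phi_i$ as in Section \ref{s6}. The tensor product
\[
\Phi=\Phi_1\otimes\dots\otimes\Phi_k:(T\boxtimes T^{op})^{\boxtimes k}\longrightarrow\N^{hol}\Bigl(\prod_iU_i\times U_i\Bigr)
\]
has dimension $O(n^d)$ for some $d$. Let $\mathbf s=((s_{i-1},s_i))_i$. Let $g\in T_{s'}^{op}$ represent $\Gamma$, and put
\[
v=x\times\delta_{s_1}\times\dots\times\delta_{s_{k-1}}\times g\ \in\ K^{top}_0\Bigl(\bigotimes_iT_{s_{i-1}}\otimes T^{op}_{s_i}\Bigr).
\]
Since $P_\gamma$ is induced by the composite of the functors $\Delta(s_{i-1},s_i)$, we have
\[
\Gamma_*P_\gamma x=\ind(\Phi_{\mathbf s*}v).
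\]

We now compute the functional $\tau\Phi_{\mathbf s*}$. At a point of the form $((t_i,t_i))_i$ the functor $\Phi$ lifts to $\N^{ex}$, so $\tau\Phi_*$ may be computed separately for each $n$. By Proposition \ref{extend}(2) and additivity, it is the functional induced by $\mathrm{ev}^{\otimes k}$. By Lemma \ref{flat}, $\tau\Phi_{\mathbf s*}$ is the parallel transport of this functional.

As the evaluation pairing is horizontal, $\tau\Phi_{\mathbf s*}$ is thus the tensor product of the pairings $(a,b)\mapsto\langle P^\nabla_{\gamma_i}a,b\rangle$, where $\gamma_i$ is the $i$-th piece of $\gamma$. The triangle identities give
\[
\tau\Ch(\Phi_{\mathbf s*}v)=\Gamma_*P_\gamma^\nabla\Ch(x),
\]
regarded as a constant sequence. By Lemma \ref{cw}, $\Gamma_*P_\gamma x$ is represented by a sequence of integers converging to this complex number. Such a sequence is eventually constant.
\end{proof}

\begin{defn}
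Let $T$ be smooth and proper over $\C$. A \emph{cycle} on $T$ consists of
\begin{itemize}
\item a smooth and proper family $\mathcal T$ over a smooth variety, and a path $\gamma$ in the base from $s$ to $s'$;
\item a class $x\in K^{top}_*(\mathcal T_s)$, and an exact $\C$-linear functor $\Gamma:\mathcal T_{s'}\to T$.
\end{itemize}
We let $K^{an}_*(T)$ be the subgroup of $\pi_*K^{as}(T)\times HP_*(T)$ generated by the pairs
\[
\bigl(\Gamma_*P_\gamma x,\ \Gamma_*P^\nabla_\gamma\Ch(x)\bigr).
\]
The map $\Ch$ is the second projection.
\end{defn}

\begin{proof}[Proof of Theorem \ref{B}]
Cycles can be pushed forward along functors, and multiplied by taking products of families. Constant paths give the map from $K^{top}_*$. This provides the functor and the factorization.

(2) Let $T'$ be a smooth and proper family, let $\gamma'$ be a path from $t$ to $t'$ in its base, and let $(\mathcal T,\gamma,x,\Gamma)$ be a cycle on $T'_t$. Consider the family $\mathcal T\boxtimes((T'_t)^{op}\otimes T')$, with the path $(\gamma,\gamma')$, the class $x\times\delta_t$ and the functor
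\[
\mathcal T_{s'}\otimes(T'_t)^{op}\otimes T'_{t'}\xrightarrow{\ \Gamma\ }T'_t\otimes(T'_t)^{op}\otimes T'_{t'}\xrightarrow{\ \mathrm{ev}\ }T'_{t'} .
\]
Both kinds of transport commute with products and with functors of families, and both are trivial on constant families. So the class of this cycle is the image of the class of the original cycle under $(P_{\gamma'},P^\nabla_{\gamma'})$. The same applies to the reverse path. Hence the groups $K^{an}_*(T'_t)$ form a sub-local system of $\pi_*K^{as}(T'_t)\times HP_*(T'_t)$, and $\Ch$ is horizontal.

(1) Proposition \ref{index} says that $K^{an}_0(\C)=\Z$, embedded diagonally in $\sZ\times\C$. Let $T$ be geometric. Since $\sZ$ is flat, Theorem \ref{A}(1) gives $\pi_*K^{as}(T)=K^{top}_*(T)\otimes\sZ$. In particular $K^{top}_*(T)\to K^{an}_*(T)$ is injective.

Let $(\xi,\zeta)\in K^{an}_i(T)$. For each $y\in K^{top}_{-i}(T^{op})$, its pairing with $y$ lies in $K^{an}_0(\C)$, so
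\[
\langle\xi,y\rangle=\langle\zeta,\Ch(y)\rangle\in\Z .
\]
The pairing on $K^{top}$ is perfect modulo torsion. Hence $\xi$ differs from an element of $K^{top}_i(T)$ by a torsion element of $K^{top}_i(T)\otimes\sZ$. Since $\sZ/m=\Z/m$, all such torsion elements lie in $K^{top}_i(T)$. So $\xi\in K^{top}_i(T)$.

Finally, $\zeta-\Ch(\xi)$ is orthogonal to the classes $\Ch(y)$, which span $HP_{-i}(T^{op})$. Therefore $\zeta=\Ch(\xi)$.
\end{proof}

\section{Applications to noncommutative deformations}\label{s8}

\begin{proof}[Proof of Corollary \ref{C}]
For $T=T_0$ every assertion follows from Lemma \ref{kunneth} and Theorem \ref{B}(1). Transport along a path gives isomorphisms on $K^{an}_*$ and $HP_*$ which commute with $\Ch$ and with the evaluation pairing. So the assertions about $K^{an}_*$ are invariant under deformation.

For the K\"unneth formula, note that the functors $\Delta(s,s')\otimes\mathrm{id}_D$ induce equivalences on $K^{as}$, by the homotopies of Section \ref{s6} tensored with $D$. These equivalences commute with the product maps.
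\end{proof}

In this situation, Blanc's classes $\Ch(K^{top}_*(T))$ lie in the lattice $\Ch(K^{an}_*(T))$. So they form a finitely generated group whose complexification injects into $HP_*(T)$. The existence of the lattice also passes to admissible subcategories of $T$, since they are retracts.

\begin{proof}[Proof of Corollary \ref{D}]
Both categories are geometric, so by Theorem \ref{B} their groups $K^{top}_*$ are isomorphic. By \cite[Corollary 1.2]{moulinos}, $K^{top}(\Perf(X,\alpha))\simeq KU^{\widetilde\alpha}(X(\C))$, and likewise for $(X',\alpha')$.
\end{proof}

We close with an example in which all the information is torsion.

\begin{exmp}
The classical Godeaux surface has an exceptional collection of length $11$ \cite{bbs}, and a Burniat surface with $K^2=6$ has one of length $6$ \cite{ao}. Their orthogonal complements have zero Hochschild homology, and their groups $K^{top}_0$ are $\Z/5$ and $(\Z/2)^6$. The phantom of Krah \cite{krah} is the complement of an exceptional collection of maximal length on a rational surface, so it has $K^{top}_*=0$.

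No invariant built from cyclic homology separates these three categories. By Theorem \ref{B}, no two of them are deformation equivalent. Moreover, every deformation of either of the first two retains its torsion in $K^{an}_0$.
\end{exmp}

\end{document}
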